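\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\E{\mathbf{E}}
\def\P{\mathbf{P}}
\def\Tr{\operatorname{Tr}}
\def\val{\operatorname{val}}
\def\CC{\mathcal{C}}
\def\CE{\mathcal{E}}
\def\aa{\mathfrak{a}}
\def\one{\mathbf{1}}
\def\vep{\varepsilon}
\def\vs{\vskip 0.25cm\noindent}

\begin{document}

\title{High Moments of Random Band Matrices\\
and the Tracy--Widom Threshold in Dimensions Five and Higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the largest eigenvalues of Gaussian Hermitian band matrices of width $W$ on the torus $(\mathbb Z/L\mathbb Z)^d$, $d\ge5$, in the limit $L,W\to\infty$.

We prove that the Tracy--Widom law, with its usual scale and a deterministic centering, holds if and only if $W/L^{1/3}\to\infty$. Its threshold therefore lies above the critical width $L^{(1-d/6)_+}$ predicted for band matrices. For $W$ of order $L^{1/3}$ the limit is the sum of independent Tracy--Widom and Gaussian variables. In a polynomial range below $L^{1/3}$ the largest eigenvalue is asymptotically Gaussian, while the gaps keep the Airy statistics. The proof uses high moments, with a truncation of the walks that have too many self-intersections.
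\end{abstract}

\section{Introduction}

The fluctuations of the extreme eigenvalues of large random matrices are the same for many different ensembles. The basic example is the Gaussian Unitary Ensemble (GUE) of size $N$, normalized to have limiting spectrum $[-2,2]$. Its eigenvalues $\lambda_1\ge\lambda_2\ge\dots$ satisfy, for each fixed $M$,
\begin{equation}\label{TW}
\big(N^{2/3}(\lambda_j-2)\big)_{j\le M}\ \Longrightarrow\ (\aa_j)_{j\le M},
\end{equation}
where $\aa_1>\aa_2>\dots$ is the determinantal Airy point process \cite{F,TW}. The law of $\aa_1$ is the Tracy--Widom law.

Ya.~Sinai and A.~Soshnikov \cite{SS,S} extended (\ref{TW}) to Wigner matrices by studying moments of order up to $N^{2/3}$. These moments are sums over closed walks, which they classified by self-intersections. O.~Khorunzhiy \cite{K} adapted the method to entries with slightly more than twelve finite moments. He first removes by truncation the rare events that would dominate the moments. He then discards the walks with too many self-intersections, and treats the multiple edges of the other walks as layers placed over a simpler walk, each with its own small factor. This scheme is our starting point.

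A band matrix is indexed by the $N=L^d$ points of a torus, and its entries are negligible at distances larger than $W$. For $d=1$, S.~Sodin \cite{So} showed that the Tracy--Widom regime is $W\gg L^{5/6}$. D.-Z.~Liu and G.~Zou \cite{LZ} studied all dimensions, for entries of deterministic modulus. They proved edge universality, with a deterministic correction to the edge, for $W\gg L^{1-d/6}$ if $d<4$ and for
\begin{equation}\label{LZ}
W\ge L^{1/3+\vep}\quad\text{if }d\ge4.
\end{equation}
They proposed $L^{(1-d/6)_+}$ as the critical width in every dimension. For $d=1,2$, F.~Yang and J.~Yin \cite{YY} proved delocalization of the edge eigenvectors above this exponent. The results of \cite{LZ2} on general variance profiles include Gaussian entries, but on the scale $N^{-2/3}$ they need $W^d$ to be at least of order $N^{2/3}$.

For $d\ge5$, the range between $L^{(1-d/6)_+}$ and (\ref{LZ}) has remained open. To resolve the edge one needs polynomials of degree $N^{1/3}$. Below $W=L^{1/3}$ this degree exceeds $W^d$, and the expectations are dominated by events of probability $\exp(-cW^d)$.

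The aim of this paper is to cross this barrier for Gaussian entries. We find that the exponent $1/3$ cannot be lowered, because the whole edge undergoes a random shift of order $(NW^d)^{-1/2}$. J.~Huang, B.~Landon and H.-T.~Yau \cite{HLY} discovered a similar transition for sparse Erd\H os--R\'enyi graphs, and we take from them the idea of a random centering. Their shift is given by $\Tr H^2$. In a band matrix, closed walks of every fixed length contribute to it at the same order.

\section{Main results and scheme of the proof}

Fix $d\ge5$ and a continuous even probability density $\varphi$ on $\mathbb R^d$, supported in $[-1,1]^d$, with $\varphi(0)>0$. Let $W=W(L)\to\infty$, $W\le L/3$, and $N=L^d$. For $x,y\in(\mathbb Z/L\mathbb Z)^d$ put
$$
S_{xy}=\frac{\varphi((x-y)/W)}{\sum_{z\in\mathbb Z^d}\varphi(z/W)},
$$
where $x-y$ is taken in $[-L/2,L/2)^d$. Let $H$ be the centered Gaussian Hermitian matrix with
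\begin{equation}
\E\, H_{xy}H_{x'y'}=S_{xy}\,\delta_{xy'}\delta_{yx'},
\end{equation}
and let $\lambda_1\ge\lambda_2\ge\dots$ be its eigenvalues. Denote
$$
v^2=\sum_{t\ge1}t\,\varphi^{*t}(0),\qquad \gamma_d=\frac{2d+6}{9d+6}.
$$
Since $d\ge5$, the series converges and $\gamma_d<1/3$. Below, $\zeta$ is a standard real Gaussian variable independent of $(\aa_j)$.

\vs{\bf Theorem 2.1.} {\it Let $W\ge L^\gamma$ with a fixed $\gamma>\gamma_d$. The following limits hold jointly for $j\le M$, for every fixed $M$.

(a) If $W/L^{1/3}\to\infty$, then $N^{2/3}(\lambda_j-2)\Rightarrow\aa_j$.

(b) If $W/L^{1/3}\to\kappa\in(0,\infty)$, then
$$N^{2/3}(\lambda_j-2-\delta)\Rightarrow\aa_j+v\kappa^{-d/2}\zeta.$$

(c) If $W/L^{1/3}\to0$, then
$$\sqrt{NW^d}\,(\lambda_1-2-\delta)\Rightarrow v\zeta,\qquad N^{2/3}(\lambda_1-\lambda_j)\Rightarrow\aa_1-\aa_j .$$
In (b) and (c), $\delta=O(W^{-2d})$ is deterministic.}

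\vs{\bf Corollary of Theorem 2.1.} {\it Let $W\to\infty$ at any rate, $W\le L/3$. There exist numbers $E_L$ such that $N^{2/3}(\lambda_1-E_L)\Rightarrow\aa_1$ if and only if $W/L^{1/3}\to\infty$.}

\vs The random shift is an explicit linear statistic. Define the Chebyshev polynomials by $P_{-1}=0$, $P_0=1$, $P_{j+1}(\lambda)=\lambda P_j(\lambda)-P_{j-1}(\lambda)$, and put
\begin{equation}\label{X}
\tau=\Big\lceil\frac{L^2}{W^2}\log^2N\Big\rceil,\qquad
X=\frac1N\Tr\big(P_\tau(H)+P_{\tau-1}(H)\big),\qquad
\sigma^2=\frac1N\sum_{t=1}^\tau t\,(S^t)_{00}.
\end{equation}
We deduce Theorem 2.1 from the following statement on high moments.

\vs{\bf Theorem 2.2.} {\it Let $W\ge L^\gamma$, $\gamma>\gamma_d$. There are events $\Omega$ with $\P(\Omega)\to1$ and numbers
\begin{equation}\label{delta}
0\le\delta\le C(W^{-d}+\tau^2/N)^2
\end{equation}
such that, for all fixed $p\ge0$ and $\chi_1,\dots,\chi_p>0$, and every real sequence $\xi=O(N^{2/3})$,
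\begin{equation}\label{main}
\E\Big[\one_\Omega\, e^{\xi X}\prod_{i=1}^p\Tr e^{\chi_iN^{2/3}(H-2-X)}\Big]
=e^{\xi\delta+\xi^2\sigma^2/2}\Big(\E\prod_{i=1}^p\sum_j e^{\chi_i\aa_j}+o(1)\Big).
\end{equation}}

\noindent{\it Remarks.}

1. In the whole range of Theorem 2.2, the points $N^{2/3}(\lambda_j-2-X)$ converge to the Airy process.

2. We treat complex Gaussian entries only. The entries of deterministic modulus used in \cite{So,LZ} are not covered.

\vs The proof goes as follows. We expand (\ref{main}) over walks and reduce the walks to diagrams, in the way of \cite{FS,So} and, for Gaussian entries, \cite{LZ2}. Along an edge of a diagram longer than $\tau$, the random walk with kernel $S$ reaches equilibrium. The remaining edges form clusters, which play the role of the layers of \cite{K}. Most clusters carry a small factor. The exceptional ones sum up to a shift of the edge and cancel against $X$. A deterministic subtraction of this kind appears in \cite{LZ}.

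The resulting series has to be cut off. Truncation of the entries does not suffice here, so we truncate the walks, at a number of self-intersections much larger than the typical one. The error factorizes into a walk on the boundary of the cutoff and a polynomial of $H$. We bound the first factor in $L^2$ and the second in operator norm. Related devices are the stopped expansions of \cite{EY} and the tangle-free walks of \cite{B}.

\section{Walks, diagrams and clusters}

Constants $c,C>0$ may depend on $d,\varphi,\gamma,p,\chi_i$ and on the bound for $\xi N^{-2/3}$. We always take $L$ large.

\subsection{Parameters and kernels}

Put
$$
n=N^{1/3},\qquad w=\max\{W^{-d},1/n\}\log^5N,\qquad A=nw,\qquad \eta=w\tau .
$$
Up to logarithmic factors, $A^2\eta$ equals $L^{2d/3+2}W^{-3d-2}$ if $W\le L^{1/3}$, and is at most $L^{(4-d)/3}$ otherwise. Hence we can fix $\vep>0$ and define $\omega_0,\omega_1$ so that
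\begin{equation}\label{par}
A^2\eta\le N^{-4\vep},\qquad \omega_0=A^2N^{\vep},\qquad \omega_1=A^2N^{\vep/2}.
\end{equation}
Note that $A\ge1$, $\tau/n\le\eta$ and $\omega_0\le n$.

Let $J$ be the matrix with all entries $1/N$. Write
\begin{equation}\label{split}
S^t=K_t+J\,\one_{t>\tau},\qquad \psi(t)=W^{-d}t^{-d/2}+1/N .
\end{equation}
We show in subsection 5.1 that, for $t\ge1$,
\begin{equation}\label{ker}
|K_t(x,y)|\le C\psi(t)e^{-2t/\tau}\le C'w\,t^{-5/2}e^{-t/\tau},\qquad \sum_y|K_t(x,y)|\le Ce^{-t/\tau}.
\end{equation}
In particular $\sigma^2\le Cw/N$. Also, $\psi(t)\le2/N$ for $t\ge\tau/8$.

Up to formula (\ref{pre}), we use only that $S$ is symmetric, stochastic, translation invariant and satisfies (\ref{ker}). The arguments thus apply also to $S=J$, that is, to the GUE, with the same values of $\tau,w,\omega_0,\omega_1$.

\subsection{Walks and gluings}

A product of traces of powers of $H$ is a sum over closed walks. Draw each walk as a polygon whose sides are its steps. By Wick's formula, the expectation is a sum over {\it gluings}: the sides are split into pairs, and the sides of each pair are identified with opposite orientations. A gluing is a graph on an oriented surface, with $V$ vertices and $E$ edges, whose faces are the polygons. A polygon without sides is an isolated vertex. The gluing contributes the sum of $\prod_{\rm edges}S_{xy}$ over all labellings of its vertices by points of the torus. Its {\it order} is
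$$
\omega=E-V+(\text{number of faces}).
$$
We write $\E_\omega$ for the contribution of the gluings of order $\omega$, extended by multilinearity to products of traces of polynomials. The {\it rank} of a graph is $E-V+(\text{number of components})$. The rank of a gluing is at most $\omega$.

For a trace $\Tr P_{j_0}(H)\cdots P_{j_l}(H)$, put a {\it flag} at each of the $l+1$ corners where a factor begins. In the formula
$P_j(\lambda)=\sum_i(-1)^i\binom{j-i}{i}\lambda^{j-2i}$,
the binomial coefficient counts the sets of $i$ disjoint pairs of consecutive sides. Gluing such a pair creates a pendant edge, which changes neither the contribution nor the order. By inclusion--exclusion, exactly those gluings remain in which every vertex of degree one carries a flag.

A factor $X$ gives the coefficient $1/N$ and a polygon with one flag and $\tau$ or $\tau-1$ sides. Erase the pendant path leading to the flag, if there is one. What remains is a polygon with $t$ sides, $1\le t\le\tau$, with a distinguished corner and with no corner at a vertex of degree one. Each such polygon arises exactly once. We call it {\it small}, and we no longer count its distinguished corner as a flag. The other polygons are {\it main}, and their flags are {\it roots}. Components made of small polygons satisfy $E\ge V$, so the number $q$ of small polygons is at most $\omega$.

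Let $k_i=\chi_in^2$, $k=\sum k_i$ and $h=k-\xi$. We define
\begin{equation}
F=e^{-hX}\prod_{i=1}^p\Tr e^{k_i(H-2)},\qquad Z_\omega=\E_\omega F,\qquad \delta=\E_2X .
\end{equation}
The left side of (\ref{main}) is $\E\,\one_\Omega F$. For fixed $\omega$, the number of gluings grows at most exponentially with the number of sides, so the Taylor series defining $Z_\omega$ converges absolutely.

For $z=m+1/m$ with $|m|$ small we have $(z-\lambda)^{-1}=\sum_jm^{j+1}P_j(\lambda)$. Therefore
\begin{equation}\label{cheb}
e^{k_i(\lambda-2)}=\sum_{j\ge0}c_{ij}P_j(\lambda),\qquad c_{ij}=\frac1{2\pi {\rm i}}\oint e^{k_i(z-2)}m^{j+1}dz .
\end{equation}
The contour $|m|=e^{-\theta}$ gives
\begin{equation}\label{coef}
|c_{ij}|\le C\exp\{Cn^2\theta^2-\theta j\},\qquad 0<\theta\le1 .
\end{equation}

\subsection{Diagrams and clusters}

For the truncation we need slightly more general objects. A {\it gluing with $l$ identifications} is a gluing together with a partition of its non-isolated vertices, such that merging each block lowers the number of vertices by $l$. Its contribution is computed on the merged graph. Its {\it size} is $r=\omega+l+1$.

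A component of the merged graph without flags is called {\it vacuum}. In each vacuum component, attach a free half-edge at the distinguished corner of its first polygon. Then erase all unflagged vertices of degree two, counting free half-edges in the degree. The result is a {\it diagram}, whose edges have lengths $t\ge1$ and kernels $S^t$.

On each edge choose one of the two terms of (\ref{split}). The edge is {\it short} if it carries $K_t$ and {\it long} if it carries $J$. All edges of small polygons are short. Cutting every long edge in the middle splits the diagram into connected {\it clusters}. For a cluster we denote by $b$ the number of its {\it legs} (halves of long edges and free half-edges), by $f$ the number of flags, and by $g$ the rank. Every cluster has a leg or a root. Since $J$ is constant, the sums over labels in different clusters factorize.

The {\it valence} of a vertex is its degree plus the number of its flags. A merged vertex has valence at least four. If a vertex of valence three has a loop, then one side of the loop is a whole face without flags, hence a small polygon. This polygon has coefficient $h/N=O(1/n)$. Summing over its length and its distinguished corner gives at most
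$$
\frac Cn\sum_{t\ge1}t\cdot wt^{-5/2}\le Cw^2 .
$$
In upper bounds we replace each such loop by a {\it light flag} of weight $Cw^2$. Isolated vertices with a single flag are treated separately. For any other cluster $\CC$, let $\val(\CC)$ be the sum of $\prod_e|K_{t_e}|$ over the lengths of its short edges and over its labels, one label being fixed.

\vs{\bf Lemma 3.1.} {\it After the replacement of loops, $s:=b+2f+g-3\ge0$ and
\begin{equation}\label{val}
\val(\CC)\le C^{s+1}w^g\tau^s .
\end{equation}
This bound remains true if each short edge gets the additional factor $e^{t_e/2\tau}$.}

\vs Lemma 3.1 is proved in subsection 5.2.

\subsection{Estimates for the classes of diagrams}

Let the number of roots be bounded. Fix a size $r=O(\omega_0)$ and set
$$
\theta=\sqrt r/n,\qquad\text{so that}\quad N\theta^3=r^{3/2},\quad w/\theta=A/\sqrt r,\quad \theta\tau\le C\eta N^{\vep/2}.
$$
Give the weight $e^{-\theta}$ to each side of a main polygon, $\theta^2$ to each root, and $(C/n)^q/q!$ to the $q$ small polygons. We bound the total absolute weight of the diagrams of size $r$.

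Every unflagged vertex has degree at least three, so a diagram has $O(r)$ edges and flags. At a merged vertex, concatenate the cyclic orders of its parts and mark the junctions. Choose a spanning forest that contains a spanning tree of every cluster, and cut all other edges in half. We obtain a plane forest with a bounded amount of information at each half-edge and flag. There are at most $C^r$ such forests, even with their components ordered. The halves can be rejoined in at most
$$
(2g_0-1)!!\prod_{\CC}(2g-1)!!
$$
ways, where $g_0$ is the rank of the graph obtained by contracting all clusters.

The factor $1/q!$ cancels the numbering of the small polygons. If there are $j$ vacuum components, ordering them gives a further factor $1/j!\le e^rr^{-j}$. The first polygon of a vacuum component and its free label thus contribute $CN/(nr)=C\theta^{-2}=C\theta^{b-3}$. Each small polygon not yet accounted for contributes at most $C\tau/n$, including the choice of its corner.

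A long edge contributes at most $1/(\theta N)$. Hence the legs and the free label of a non-vacuum cluster give
$$
N(\theta N)^{-b/2}=(N\theta^3)^{1-b/2}\,\theta^{b-3}.
$$
The exponents $1-b/2$ add up to $O(1)-g_0$. By Lemma 3.1, the total weight is at most
\begin{equation}\label{master}
C^r\max\ r^{-g_0/2}\prod_{\CC}Q(\CC),\qquad
Q(\CC)=g!\,(\theta\tau)^s\Big(\frac A{\sqrt r}\Big)^{g+2f_1}\Big(\frac\tau n\Big)^{q_1}.
\end{equation}
The maximum is over the diagrams, $f_1$ is the number of light flags of $\CC$, and $q_1$ is the number of its small polygons that were charged $C\tau/n$.

Suppose that $s\ge1$. Since $\CC$ has a leg or a root, $g+2f_1\le s+2$. Thus $g!\le C^sr^{s-1}$ and $f_1\le3s/2$, and (\ref{par}) gives
\begin{equation}\label{small}
N^{\vep f_1}Q(\CC)\le A^2\eta\,(r\eta)^{s-1}(CN^{2\vep})^s\le(CN^{-\vep})^s .
\end{equation}

Suppose that $s=0$. The case $(b,f,g)=(0,1,1)$ has been excluded by the replacement of loops. A single vertex with three legs, or with one leg and one root, has $Q=1$. We call these two clusters {\it plain}. The remaining ones are
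\begin{equation}\label{exc}
(b,f,g)=(1,1,0)\text{ with a light flag},\qquad(1,0,2),\qquad(2,0,1).
\end{equation}
They satisfy $Q\le2A^2/r$ in the first two cases and $Q\le A/\sqrt r$ in the third.

Finally, a non-plain cluster has $O(s+1)$ edges, flags and small polygons. Therefore
\begin{equation}\label{size}
r\le C\Big(1+g_0+\sum_{\CC\text{ not plain}}(s+1)\Big).
\end{equation}

\vs{\bf Lemma 3.2.} {\it Let $B_r$ be the total contribution of the gluings with identifications of size $r$. Here the number of roots is bounded, each side of a main polygon has weight $e^{-\sqrt r/n}$, and the small polygons have weight $(C/n)^q/q!$. For every fixed $C_1$,
$$
C_1^rB_r\le N^Ce^{CA^2}\quad(r\le C_1\omega_0),\qquad B_r\le N^{-c\omega_0}\quad(\omega_0/C_1\le r\le C_1\omega_0).
$$}

\noindent{\it Proof.} Restoring the isolated roots and removing the weights $\theta^2$ costs at most $N^C$. By (\ref{master})--(\ref{size}), we have $B_r\le N^CC^r(A^2/r)^{Cr}$ for $r\le A^2$, and $B_r\le N^CC^r(A^2/r)^{cr}$ for $r\ge A^2$. Both assertions follow. $\square$

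\section{Estimates of moments and proofs of the theorems}

We first sum the terms $Z_\omega$ with $\omega\le\omega_0$. We then show that this sum approximates $\E\,\one_\Omega F$.

\subsection{Cancellation of the exceptional clusters}

Put $\Phi=\xi\delta+\xi^2\sigma^2/2$, and define $R_\omega$ by the identity of formal series
\begin{equation}\label{R}
\sum_\omega R_\omega u^\omega=e^{-u^2\Phi}\sum_\omega Z_\omega u^\omega .
\end{equation}

\vs{\bf Lemma 4.1.} {\it We have $\sum_{\omega\le\omega_0}R_\omega=R^{\rm pl}+o(1)$, where $R^{\rm pl}$ is bounded and depends neither on $S$ nor on $\xi$.}

\vs{\it Proof.} Since $\xi=k-h$, we can write
\begin{equation}\label{fact}
e^{-u^2\Phi}=e^{u^2(h\delta-h^2\sigma^2/2)}\ \E_\zeta\, e^{ky},\qquad y=u^2(h\sigma^2-\delta)+{\rm i}u\sigma\zeta .
\end{equation}

{\it The first factor.} Consider two kinds of vacuum components, both of order two. The first is a single small polygon glued into a graph of rank two. Its total weight is $-h\delta$. The second consists of two small polygons glued along a cycle. Its total weight is $\frac12(h/N)^2\sum_{t\le\tau}t\Tr S^t=h^2\sigma^2/2$. By the exponential formula, the first factor of (\ref{fact}) removes all gluings that contain such components.

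{\it The second factor.} Multiplication by $e^{k_iy}$ replaces $(z_i-H)^{-1}$ in the contour integral by $\sum_ly^l(z_i-H)^{-l-1}$. It therefore adds flags of weight $y$ to the main polygons. After averaging over $\zeta$ we get {\it single} flags of weight $h\sigma^2-\delta$, and {\it tied} pairs of flags of weight $-\sigma^2$. A single flag or a tied pair adds two to the order. We count all these flags as light.

Thus $R_\omega$ is a contour integral of a sum over diagrams, in which each side and each flag of the $i$th main polygon has the factor $m_i$. Put $r=\omega+1$ and move the contours to $|m_i|=e^{-\theta}$, $\theta=\sqrt r/n$. An isolated root contributes the separate factor
$$
Nc_{i0}=\frac N{2\pi}\int_{-2}^2e^{k_i(\lambda-2)}\sqrt{4-\lambda^2}\,d\lambda=O(1).
$$
Let $\rho=\prod_i(1+|1-m_i|/\theta)$, with the product over the other main polygons.

{\it Clusters with one leg.} Consider the end of a long edge that lies in a face with variable $m$. The following clusters can be exchanged at this end without changing the order or the rest of the diagram:
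\begin{itemize}
\item one vertex with a single flag, of weight $m(h\sigma^2-\delta)$;
\item one vertex with a loop bounding a small polygon, of total weight $-\frac hN\sum_{t\le\tau}t\,m^t(S^t)_{00}$;
\item a cluster of rank two without flags and without small polygons, of total weight denoted by $\delta(m)$.
\end{itemize}
These weights are computed with one label fixed. A cluster of the last kind is a one-face gluing of rank two with a distinguished corner, namely the corner of the leg. At $m=1$, those with at most $\tau$ sides give exactly $\delta$. The others give $O(w\tau^2/N)$, by subsection 5.2. The last assertion of Lemma 3.1 gives $|\delta(m)-\delta(1)|\le C|1-m|\tau w^2$. Since $\tau/N\le\theta w$, the sum $y_1$ of the three weights satisfies
\begin{equation}\label{y1}
|y_1|\le C\rho\,\theta\tau w^2,\qquad\text{so}\qquad \theta^{-2}|y_1|\le C\rho A\eta .
\end{equation}

{\it Clusters with two legs.} A cluster of type $(2,0,1)$ without small polygons is a cycle with one leg on each side. The face that arrives along a leg goes around the cycle and returns along the same leg. We may therefore delete the cycle and end the two legs by two vertices carrying a tied pair. This preserves the faces and the order. With $K_0=I$, the two alternatives have total weight $N^2y_2$, where
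$$
y_2=-mm'\sigma^2+\frac1{N^2}\sum_{t\ge1}\sum_{t'=0}^{t-1}(mm')^t\,\Tr K_{t'}K_{t-t'}
$$
and $m,m'$ are the variables of the two faces. At $m=m'=1$ the terms with $t\le\tau$ add up to $\sigma^2$. By (\ref{ker}), the terms with $t>\tau$ give $O(\tau^2/N^2)$. Hence
\begin{equation}\label{y2}
|y_2|\le C\rho\,\theta\tau w/N,\qquad\text{so}\qquad r\theta^{-4}|y_2|\le C\rho\eta .
\end{equation}

Different exchanges concern disjoint clusters, and no exchange alters any other cluster. We can thus sum over all of them independently. We represent the results by flagged ends of weight $y_1$ and by tied pairs of ends of weight $y_2$.

{\it The remaining sum.} On the contour $m=e^{-\theta+{\rm i}\phi}$, $|\phi|\le\pi$, we have $\operatorname{Re}z-2\le C\theta^2-c\phi^2$ and $|dz|\le C(\theta+|\phi|)\,d\phi$. Consequently
$$
\oint|e^{k_i(z-2)}|\,(1+|1-m|/\theta)^{Cr}\,|dz|\le (C')^r\theta^2 .
$$
This absorbs the powers of $\rho$ and gives each root the weight $\theta^2$, so (\ref{master}) applies. The choice of ties costs an additional factor $Cr$ per tied pair.

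A single flag has weight $O(w^2)$. A tied pair not covered by (\ref{y2}) has at least one flag in a cluster with $s\ge1$. If both flags are in such clusters, charge each with $\sigma\sqrt r\le CN^\vep w^2$. Otherwise, charge the flag in the cluster with $s=0$ with $\theta^2N^{-\vep}$, and its partner with $r\sigma^2\theta^{-2}N^\vep\le CN^\vep w^2$. The extra factors $N^\vep$ are allowed by (\ref{small}).

The other clusters from (\ref{exc}) are either covered by (\ref{y1}) and (\ref{y2}), or have $q_1\ge1$ and hence $Q\le2A^2\eta$. Thus every non-plain cluster contributes at most $(CN^{-\vep})^{\max(s,1)}$.

By (\ref{size}) and $r\le N$, the diagrams of size $r$ have total absolute weight at most $C^rr^{-cr}$. For fixed $r$, those with a non-plain cluster contribute $o(1)$. The others contain only long edges and roots. Let $R^{\rm pl}$ be their sum over $\omega\le\omega_0$. Dominated convergence completes the proof. $\square$

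\subsection{Truncation of the walks}

Put $j_*=n\sqrt{\omega_0}$. We consider products
\begin{equation}\label{Y}
Y=\frac{(n^2X)^q}{q!}\prod_{i=1}^{p'}\Tr P_{j_i}(H)\quad\text{and}\quad YP_j(H),\qquad q\le\frac{\omega_0}4,\quad p'\le p,\quad j_i,j\le j_* .
\end{equation}
A {\it configuration} for such a product consists of labelled walks, one for each factor, and a partial pairing of their steps. Paired steps run along the same edge in opposite directions, and two consecutive steps of one walk are never paired. The first and last steps of a closed walk do not count as consecutive through its starting point. Unpaired steps are called {\it open}.

Apart from its numerical coefficient, the product equals the sum over configurations of
\begin{equation}\label{chaos}
\prod_{\rm pairs}S_{xy}\ \cdot\ {:}\prod_{\rm open\ steps}H_{xy}{:}\ ,
\end{equation}
where the colons denote the Wick product. This follows by induction. On multiplication by $H$, the new step either stays open or is paired with an open step. Pairing it with the preceding step of the same walk gives the term $P_{j-1}$ of the recurrence.

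Gluing the paired steps gives a graph with $V$ vertices and $E$ edges, open steps included. Distinct vertices of this graph may have equal labels. Let $e$ be the number of vertices incident to open steps, minus the number of distinct labels on them. We measure the self-intersections of the configuration by
$$
\nu=E-V+(\text{number of walks})+e .
$$
Square brackets will denote the sum of (\ref{chaos}) restricted to $\nu\le\omega_0$. If no step is open, then $\nu=\omega$. Therefore
\begin{equation}\label{EY}
\E\,[Y]=\sum_{\omega\le\omega_0}\E_\omega Y .
\end{equation}

A {\it boundary term} is a sum over the configurations with $|\nu-\omega_0|\le10$ for a product (\ref{Y}), each multiplied by a deterministic number in $[-1,1]$. Appending a step or closing a walk changes $\nu$ by at most five. Starting a new walk does not change it. Hence
$$
\CE_{j+1}=[YP_{j+1}(H)]-[YP_j(H)]\,H+[YP_{j-1}(H)]
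$$
is a sum of two boundary terms, of lengths $j+1$ and $j-1$. In the second one, the label between the last two steps, which are paired, has been summed out. Solving the recurrence, we obtain
\begin{equation}\label{Duh}
[YP_j(H)]=[Y]\,P_j(H)+\sum_{i=1}^j\CE_i\,P_{j-i}(H).
\end{equation}
Similarly,
\begin{equation}\label{close}
[Y\Tr P_j(H)]-\Tr\,[YP_j(H)]\quad\text{is a boundary term.}
\end{equation}

Let $F'$ be obtained from $F$ by keeping the terms $j\le j_*$ in (\ref{cheb}) and the terms $q\le\omega_0/4$ in the Taylor series of $e^{-hX}$. Define $[F']$ term by term.

\vs{\bf Lemma 4.2.} {\it Let $|\cdot|$ denote the absolute value or the Hilbert--Schmidt norm. Every boundary term $\CE$ satisfies $\E|\CE|^2\le N^{-c\omega_0}$. Moreover, for $q\le\omega_0/4$ and $j\le j_*$,
$$
\E\big|[F']\big|^2+\E\big|[(n^2X)^q/q!]\big|^2+e^{-j^2/n^2}\,\E\big|[P_j(H)]\big|^2\le N^Ce^{CA^2}.
$$}

\noindent{\bf Lemma 4.3.} {\it The event $\Omega=\{\|H\|\le2+\omega_1/n^2,\ |X|\le\omega_1/n^2\}$ satisfies $\P(\Omega^c)\le e^{-c\omega_1}$.}

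\vs These lemmas are proved in subsections 5.3 and 5.4.

\subsection{Proof of Theorem 2.2}

The difference $\E\,\one_\Omega F-\sum_{\omega\le\omega_0}Z_\omega$ is the sum of four terms:
\begin{align*}
\Delta^{(1)}&=\E\,\one_\Omega(F-F'),&\Delta^{(2)}&=\E\,\one_\Omega(F'-[F']),\\
\Delta^{(3)}&=-\E\,\one_{\Omega^c}[F'],&\Delta^{(4)}&=\E\,[F']-\sum_{\omega\le\omega_0}Z_\omega .
\end{align*}
On $\Omega$ we have
\begin{equation}\label{onO}
\|P_j(H)\|\le(j+1)e^{j\sqrt{\omega_1}/n},\qquad |hX|\le C\omega_1 .
\end{equation}

{\it Estimate of $\Delta^{(1)}$.} Use (\ref{coef}) with $\theta=a\sqrt{\omega_0}/n$, where $a>0$ is a small constant. By (\ref{onO}), every discarded tail is at most $e^{-c\omega_0}$ on $\Omega$. Each factor of $F$ is at most $e^{C\omega_1}$ there. Thus $|\Delta^{(1)}|\le e^{-c\omega_0}$.

{\it Estimate of $\Delta^{(2)}$.} Apply (\ref{Duh}) and (\ref{close}) to one factor after another. We obtain at most $N^C$ error terms. Each is a boundary term multiplied by some $P_{j-i}(H)$ and by the remaining untruncated factors. By (\ref{onO}), these multipliers and the coefficients are at most $e^{C\omega_0}$ on $\Omega$. Here we distribute $1/q!$ by the inequality $1/q!\le1/(q'!\,(q-q'-1)!)$. Lemma 4.2 gives $|\Delta^{(2)}|\le N^{-c\omega_0}$.

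{\it Estimate of $\Delta^{(3)}$.} The Cauchy--Schwarz inequality and Lemmas 4.2 and 4.3 give $|\Delta^{(3)}|\le e^{-c\omega_1}$.

{\it Estimate of $\Delta^{(4)}$.} By (\ref{EY}), this term consists of the gluings of order at most $\omega_0$ that have $q>\omega_0/4$ or some $j_i>j_*$. In the first case $\omega>\omega_0/4$, and the second bound of Lemma 3.2 applies. In the second case, (\ref{coef}) with $\theta=(\sqrt r+a\sqrt{\omega_0})/n$ gives $|c_{ij}|\le C^re^{-j\sqrt r/n}e^{-c\omega_0}$, and the first bound applies. Hence $|\Delta^{(4)}|\le e^{-c\omega_0}$.

\vs Next, $|\Phi|\le CA^2$. By (\ref{R}), the difference between $e^{-\Phi}\sum_{\omega\le\omega_0}Z_\omega$ and $\sum_{\omega\le\omega_0}R_\omega$ consists of terms $Z_\omega(-\Phi)^i/i!$ with $\omega_0/2\le\omega\le\omega_0$ or $i\ge\omega_0/4$. By Lemma 3.2 their sum tends to zero. Lemma 4.1 now yields
\begin{equation}\label{pre}
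e^{-\Phi}\,\E\,\one_\Omega F=R^{\rm pl}+o(1).
\end{equation}

To identify the limit of $R^{\rm pl}$, take $S=J$. Then $\sigma\le\tau/N$ and $\delta\le C\tau^4/N^2$, so both are $o(n^{-2})$. Formula (\ref{pre}) with $p=0$, where $R^{\rm pl}=1$, and $\xi=\pm n^2$ shows that $n^2X\to0$ in probability.

By (\ref{TW}), the points $x_j=n^2(\lambda_j-2-X)$ converge to $(\aa_j)$. By (\ref{pre}) with $\xi=0$, each variable $\one_\Omega\sum_je^{\chi x_j}$ has bounded moments of every order. Since
$$
\sum_{j>M}e^{\chi x_j}\le e^{\chi x_M/2}\sum_je^{\chi x_j/2},
$$
these variables converge jointly in distribution to $\sum_je^{\chi\aa_j}$, and their joint moments converge too. Therefore $R^{\rm pl}\to\E\prod_i\sum_je^{\chi_i\aa_j}$.

As $R^{\rm pl}$ does not depend on $S$, this proves (\ref{main}). The bound (\ref{delta}) is obtained in subsection 5.2. $\square$

\subsection{Proof of Theorem 2.1 and its corollary}

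Let $x_j=n^2(\lambda_j-2-X)$, and consider the probability measure with density proportional to $\one_\Omega e^{\xi X}$. By Theorem 2.2, the Laplace transforms of all moment measures of $\sum_j\delta_{x_j}$ converge on $(0,\infty)^p$ to those of the Airy process. We conclude as in \cite{S}. By the continuity theorem, the joint moments of the numbers of points in half-lines $(x,\infty)$ converge. For the Airy process these numbers have exponential moments, being sums of independent Bernoulli variables with finite total mean. They therefore converge in distribution. Thus, for every bounded continuous $G$,
\begin{equation}\label{joint}
e^{-\xi^2\sigma^2/2}\,\E\big[\one_\Omega\,e^{\xi(X-\delta)}G(x_1,\dots,x_M)\big]\to\E\,G(\aa_1,\dots,\aa_M).
\end{equation}

In case (a), we have $W^{-d}+\tau^2/N=o(1/n)$. By (\ref{delta}) and (\ref{ker}), both $\delta$ and $\sigma$ are $o(n^{-2})$. Taking $G=1$ and $\xi=\pm n^2$, we get $n^2X\to0$ in probability. The choice $\xi=0$ then proves (a).

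In cases (b) and (c), we have $W^d(S^t)_{00}\to\varphi^{*t}(0)$ for every fixed $t$. Also $W^d\tau^2/N=O\big((W/L)^{d-4}\log^4N\big)\to0$. Dominated convergence based on (\ref{ker}) gives $NW^d\sigma^2\to v^2$, and (\ref{delta}) gives $\delta=O(W^{-2d})$.

In particular $1/\sigma=O(n^2)$, so (\ref{joint}) holds with $\xi=x/\sigma$ for every real $x$. The continuity theorem for Laplace transforms gives
$$
\big((X-\delta)/\sigma,\ x_1,\dots,x_M\big)\Longrightarrow(\zeta,\aa_1,\dots,\aa_M).
$$
Since $\lambda_j=2+X+x_j/n^2$ and $n^2\sigma\sim v(L^{1/3}/W)^{d/2}$, statements (b) and (c) follow. $\square$

\vs In the corollary, sufficiency is statement (a). For necessity, pass to a subsequence along which $W/L^{1/3}\to\kappa<\infty$. If $\kappa>0$, the limit in (b) has larger variance than $\aa_1$, so it is not a translate of $\aa_1$. If $\kappa=0$, note that $N^{-1}\Tr H$ is Gaussian and independent of the traceless part of $H$. Its variance $S_{00}/N$ is much larger than $N^{-4/3}$. Hence $N^{2/3}(\lambda_1-E_L)$ is not tight for any choice of $E_L$. $\square$

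\section{Background statements and auxiliary estimates}

\subsection{Proof of (\ref{ker})}

Denote the eigenvalues of $S$ by $\hat S(\alpha)$, $\alpha\in\frac{2\pi}L\mathbb Z^d\cap(-\pi,\pi]^d$. The distribution $S_{0\cdot}$ dominates a fixed multiple of the uniform distribution on a cube of side $cW$. Therefore
$$
|\hat S(\alpha)|\le\exp\{-c\min(1,W^2|\alpha|^2)\}.
$$
Plancherel's identity gives $N^{-1}\sum_\alpha\hat S(\alpha)^2\le CW^{-d}$. Put $T=L^2/W^2$. For $t\ge2$,
$$
|(S^t)_{xy}-1/N|\le\frac1N\sum_{\alpha\ne0}e^{-ctW^2|\alpha|^2}+CW^{-d}e^{-ct}\le CW^{-d}t^{-d/2}e^{-c't/T}.
$$
The final bound is clear for $t=1$. This proves the first inequality of (\ref{ker}), and the second follows from $\tau^{5/2}/N\le Cw$. The absolute row sums of $K_t$ equal one for $t\le\tau$. For $t>\tau$ they are at most $C(T/t)^{d/2}e^{-c't/T}$. $\square$

\subsection{Proof of Lemma 3.1}

A single vertex with one leg and one flag, or with two flags and nothing else, has $\val=1$. For these the lemma is clear.

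In any other cluster, move each flag that is not already alone at a leaf to the end of a new edge of length zero. Then split each vertex of degree at least four into a path of cubic vertices, joined by edges of length zero. All new edges carry the identity kernel, and they form a forest.

The splitting can be done without leaving loops. Indeed, only the two end vertices of the path receive two old half-edges, and any four half-edges can be divided into two pairs neither of which is a loop. We obtain a loopless graph with $f$ leaves, all other vertices being cubic. It has $b+2f+3g-3=s+2g$ edges.

A connected subgraph with $a$ vertices has at most $2a-2$ edges. For $a=1$ this is the absence of loops. For $a=2$, a triple edge would exhaust the cluster, which has a leg or a flag. For $a\ge3$ we use the bound $\lfloor3a/2\rfloor$. It follows that a subgraph of rank $j$ has at least $2j$ edges. In particular $s\ge0$.

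Order the edges by length, $t_1\le t_2\le\dots$, as in the sector decomposition of Feynman integrals \cite{H}. Build a spanning tree by taking the edges in this order and rejecting those that close a cycle. Rejected edges have positive lengths, and the $j$th rejected edge has index at least $2j$. Bound the rejected kernels by their maxima and sum the labels along the tree. By (\ref{ker}), the result is at most
$$
C^{s+2g}\,w^g\prod_{i\le2g}\max(1,t_i)^{-5/4}\prod_ie^{-t_i/\tau}.
$$
There are at most $2^{s+2g}$ choices for the set of the $2g$ shortest edges. Summation over the length gives a constant for each of them, and $C\tau$ for each of the other $s$ edges. This remains so with the additional factors $e^{t_i/2\tau}$. Since $g\le s+2$, the lemma follows. $\square$

\vs We also need the case of a one-face gluing of rank two with one leg. Here there are four edges. None of them is a bridge, so the longest one is rejected. Reading $\psi(0)$ as $\psi(1)$, the same argument gives the bound
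$$
C\sum_{t_1\le t_2\le t_3\le t_4}\psi(t_2)\psi(t_4)\,e^{-(t_2+t_4)/\tau}\le C(W^{-d}+\tau^2/N)^2 .
$$
This proves (\ref{delta}). If the face has more than $\tau$ sides, then $t_4>\tau/8$ and $\psi(t_4)\le2/N$. Such terms contribute $O(w\tau^2/N)$, as claimed in subsection 4.1.

\subsection{Proof of Lemma 4.2}

The second moment of a sum of terms (\ref{chaos}) is a sum over two configurations, the second one reversed, and over pairings of the open steps of the first with those of the second. This is a sum over labelled gluings with nonnegative weights, so all coefficients may be replaced by upper bounds for their absolute values.

In the matrix case, the two last walks form one main polygon with two roots. The inequality $1/(q!\,q'!)\le2^{q+q'}/(q+q')!$ shows that the small polygons have the weights allowed in Lemma 3.2.

{\it Upper bound for the order.} Let one prime refer to the second configuration, and two primes to the resulting gluing. Suppose that each configuration has $o$ open steps, incident to $a$ and $a'$ vertices respectively.

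These vertices carry $a-e$ distinct labels, so they give at least $a-e$ vertices of the gluing. The other vertices remain distinct, apart from at most two identifications at the ends of the last walks. Thus
$$
E''=E+E'-o,\qquad V''\ge(V-a)+(V'-a')+(a-e)-2 .
$$
The graph of open steps has at most two vertices of odd degree, so $a'\le o+1$. Consequently
$$
\omega''\le\nu+\nu'+3\le3\omega_0 .
$$
The second assertion of the lemma now follows from the first bound of Lemma 3.2. For $[F']$ we use (\ref{coef}), and for $[P_j(H)]$ we use $e^{2j\sqrt r/n}\le e^{r+j^2/n^2}$.

{\it Lower bound for the size.} For a boundary term, take the vertices of the gluing that are incident to formerly open steps, and merge those with equal labels. This requires $l\le e\le\nu$ identifications. The merged vertices do not lie on the pendant paths erased from small polygons, except possibly at their bases.

The merged graph contains an image of the graph of the first configuration, with the same edges and at most $V-e$ vertices. Comparing ranks, we get
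$$
\omega''+l\ge E-V+e=\nu-(\text{number of walks})\ge\omega_0/2 .
$$
The size therefore lies between $\omega_0/2$ and $5\omega_0$, and the second bound of Lemma 3.2 applies. The main polygons have $O(j_*)$ sides, so removing their weights costs only $e^{C\omega_0}$. This proves the first assertion. $\square$

\subsection{Proof of Lemma 4.3}

Apply (\ref{Duh}) with $Y=1$ and $j=\lfloor n\sqrt{\omega_1}\rfloor$. By Lemma 4.2, $\sum_i\|\CE_i\|\le1/2$ outside an event of probability $N^{-c\omega_0}$.

Suppose that $\|H\|>2+\omega_1/n^2$. Then $\|P_i(H)\|\le\|P_j(H)\|$ for $i\le j$, and $\|P_j(H)\|\ge e^{0.9\,\omega_1}$. The error in (\ref{Duh}) can thus be absorbed, and we get
$$
\big\|[P_j(H)]\big\|\ge\tfrac12e^{0.9\,\omega_1}.
$$
By Lemma 4.2, this has probability at most $N^Ce^{CA^2-0.8\,\omega_1}$.

Now assume $\|H\|\le2+\omega_1/n^2$. Put $Y_i=(n^2X)^i/i!$ and $q=\lfloor\omega_1\rfloor$. Repeated use of (\ref{Duh}) and (\ref{close}) gives
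$$
Y_q=[Y_q]+\sum_{i<q}D_iY_i .
$$
By Lemma 4.2 and the first bound of (\ref{onO}), we have $\sum_i|D_i|\le1/2$ outside an event of probability $N^{-c\omega_0}$.

If $n^2|X|>\omega_1$, then $|Y_i|\le|Y_q|$ for $i\le q$, and $|Y_q|\ge q^q/q!\ge e^{q/2}$. Hence $|[Y_q]|\ge e^{q/2}/2$, which has probability at most $N^Ce^{CA^2-q}$. Since $\omega_1=A^2N^{\vep/2}$, the lemma follows. $\square$

\section{Summary}

We have computed the high moments of Gaussian Hermitian band matrices in dimensions $d\ge5$, on an event of probability close to one, in a range where the unrestricted moments are governed by rare events. Two steps make this possible. The walks are truncated by their number of self-intersections. The short cycles that do not carry a small factor are summed into a random shift of the edge.

As a result, the Tracy--Widom law with deterministic centering holds exactly when $W\gg L^{1/3}$. We have also identified the limit at this threshold, and below it down to $W=L^\gamma$ for any $\gamma>(2d+6)/(9d+6)$.

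The last restriction comes from (\ref{par}), and we do not expect it to be optimal. For narrower bands we have proved only that the Tracy--Widom law fails on its usual scale. The limiting distribution there remains open. We have not treated non-Gaussian entries, real symmetric matrices, or the dimension $d=4$, where the series for $v^2$ diverges logarithmically.

\end{document}
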